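\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Glob}{\operatorname{Glob}}
\newcommand{\Ej}{\operatorname{Ej}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Generic Global Existence for Classical Atoms with Any Number of Electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
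A classical atom consists of $N$ electrons and a nucleus of charge $Z$, moving under Coulomb forces. Its solutions can cease to exist in finite time. We show that the initial conditions of global solutions form a dense $G_\delta$ set. This holds for every $N$, every finite or infinite nuclear mass, and every $Z$ outside a finite set that depends only on $N$. The proof combines symplectic rigidity, in the form of the involutivity of microsupports of sheaves, with an instability shared by all central configurations of two or more electrons.
\end{abstract}

\section{Introduction and Main Result}\label{sec:intro}

Let $q_1,\dots,q_N\in\bR^3$ be the positions of $N$ electrons of mass $1$ and charge $-1$, measured from a nucleus of charge $Z>0$ and mass $1/\kappa$. Here $\kappa\ge0$, and $\kappa=0$ describes a fixed nucleus. We write $r_i:=|q_i|$ and $r_{ij}:=|q_i-q_j|$, and denote by $Q$ the set of configurations for which all these distances are positive. In the center of mass frame, the motion on $P:=T^*Q$ is generated by $H:=K-U_N$, with
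\begin{equation}\label{eq:H}
K(p):=\frac12\sum_{i=1}^N|p_i|^2+\frac\kappa2\Big|\sum_{i=1}^Np_i\Big|^2,\qquad
U_N(q):=\sum_{i=1}^N\frac Z{r_i}-\sum_{i<j}\frac1{r_{ij}} .
\end{equation}
The solution through $x\in P$ exists on a maximal interval $(T^-(x),T^+(x))$. The sets $\{T^+>T\}$ and $\{T^-<-T\}$ are open, so that
\[\Glob:=\{x\in P\mid T^\pm(x)=\pm\infty\}\]
is a $G_\delta$ set. We ask whether it is dense. We shall have to exclude the charges that allow a static equilibrium:
\[\cZ_N:=\{Z>0\mid U_k\text{ has a critical point for some }1\le k\le N\}.\]

\begin{Lemma}\label{lem:finite}
$\cZ_N$ is a finite set of algebraic numbers.
\end{Lemma}
\begin{proof}
By Euler's identity, $U_k$ vanishes at its critical points. So $Z$ is a critical value of $\sum_{i<j}r_{ij}^{-1}/\sum_ir_i^{-1}$. This function is smooth and semialgebraic over $\mathbb Q$. By Sard's theorem and the Tarski--Seidenberg theorem, its critical values form a null set that is semialgebraic over $\mathbb Q$.
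\end{proof}

\begin{Example}[Two electrons]
At an equilibrium, two electrons lie on opposite sides of the nucleus, with $Z/r_1^2=1/(r_1+r_2)^2=Z/r_2^2$. Thus $\cZ_2=\{1/4\}$. \hfill$\Diamond$
\end{Example}

\begin{ThmA}
Let $N\ge1$, $\kappa\ge0$ and $Z\in(0,\infty)\setminus\cZ_N$. Then $\Glob$ is a dense $G_\delta$ subset of $P$.
\end{ThmA}

\begin{Remark}[Earlier work]\leavevmode
\begin{enumerate}
\item By Kato's theorem \cite{Ka}, the quantum dynamics of an atom is global. Generic global existence for classical point charges is the electrical version of the first problem in Simon's list \cite{Si}. It is recorded as open in \cite{Ki}.
\item A singularity is called a \emph{collision} if $q(t)$ has a limit. Collisions have measure zero for any number of bodies. This is due to Saari \cite{Sa1} for gravitation, and to Fleischer and Knauf \cite{FK} for a class of forces that includes \eqref{eq:H}. See also \cite{DQ}.
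\item The obstacle is the possibility of \emph{non-collision singularities}, like those of Xia \cite{Xi}. They are known to have measure zero for four bodies \cite{Sa2,Fl} and for two bodies among fixed centers \cite{Fl}. Quaschner \cite{Qu} treats singularities that decouple into subsystems of at most four bodies. These results rest on volume estimates. For atoms with four or more electrons we know of no earlier proof that $\Glob$ is dense. \hfill$\Diamond$
\end{enumerate}
\end{Remark}

\begin{Remark}[Scope of Theorem A]\leavevmode
\begin{enumerate}
\item The theorem concerns Baire category. It does not assert that $\Glob$ has full measure.
\item For given $N$ it covers all but finitely many charges, and for transcendental $Z$ it covers all $N$. We do not know whether some $\cZ_N$ contains an integer. For $Z\in\cZ_N$ we only show that the non-collision singularities contain no open set, see Remark \ref{rem:exc}. \hfill$\Diamond$
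\end{enumerate}
\end{Remark}

In place of volume we use a symplectic notion of smallness. We call a subset of a symplectic manifold \emph{thin} if it is covered by countably many $C^1$ symplectic submanifolds of codimension two. Locally, such a submanifold has the form $\{f_1=f_2=0\}$, with Poisson bracket $\{f_1,f_2\}\ne0$. For a sequence of sets $A_n$, we denote by $\limsup A_n$ the set of accumulation points of sequences $y_n\in A_n$.

\begin{ThmB}
Let $X=\bR^d$ and $\ell,f\in C^\infty(X)$, with $f\ge0$ compactly supported and not identically zero. Set
\[\Lambda:=\big\{(u,d\ell(u)),\ (u,d\ell(u)-df(u))\ \big|\ u\in\supp f\big\}\subseteq T^*X .\]
With every time-one map $\varphi$ of a compactly supported Hamiltonian on $T^*X$ one can associate a continuous function $\beta_\varphi:X\to[0,\infty)$, so that the following holds.
\begin{enumerate}
\item $\sup\beta_\varphi\ge\max f/(d+2)$, and $\beta_\varphi(u)=0$ if $\varphi(\Lambda)\cap T_u^*X=\emptyset$.
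\item Let $\gamma:[0,1]\to X$ be smooth and $g\ge0$ continuous, with $|\langle v,\gamma'(s)\rangle|\le g(s)$ whenever $(\gamma(s),v)\in\varphi(\Lambda)$. Then
\[|\beta_\varphi(\gamma(1))-\beta_\varphi(\gamma(0))|\le2\int_0^1g(s)\,ds .\]
\item Let $u_n\to u_\infty$ and $\inf_n\beta_{\varphi_n}(u_n)>0$. If $v$ is bounded on $\bigcup_n\varphi_n(\Lambda)\cap T^*\Omega$ for an open neighborhood $\Omega$ of $u_\infty$, then $T^*\Omega\cap\limsup\varphi_n(\Lambda)$ is not thin.
\end{enumerate}
\end{ThmB}

We prove Theorem A by contradiction, starting from an open set of solutions that are all singular by time $T$. Section \ref{sec:reg} regularizes the collisions of a single electron with the nucleus. In Section \ref{sec:approx} we approximate the dynamics by complete flows and apply Theorem B to their time-$T$ maps. Momenta grow at most like the integrable function $r^{-1/2}$, so $\beta_\varphi$ cannot concentrate near the nucleus. This produces a limit set that is not thin, although it consists of orbits ejected from multiple collisions. Sections \ref{sec:asym} and \ref{sec:saddle} show that such orbits form a thin set. Theorem B is proved in Section \ref{sec:sheaves}, the only place where sheaves occur. Section \ref{sec:open} lists what remains open.

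The letters $c$ and $C$ in estimates denote positive constants that may change from line to line.

\section{Regularization of Binary Collisions}\label{sec:reg}

We apply the Kustaanheimo--Stiefel transformation \cite{KuS} to all electrons at once, with a product of distances as time factor, as in \cite{He}. The Hopf map $h:\bC^2\to\bR\times\bC=\bR^3$, $h(a,b):=(|a|^2-|b|^2,2a\bar b)$, satisfies
\[|h(u)|=|u|^2,\qquad Dh(u)u=2h(u),\qquad Dh(u)Dh(u)^\top=4|u|^2\,\mathrm{Id}.\]
Set $X:=(\bC^2)^N$ and $q=\pi(u):=(h(u_1),\dots,h(u_N))$. Let $X'\subseteq X$ be the open set where all $r_{ij}$ are positive. On $X'$ at most one $u_i$ vanishes. Over $X'':=\pi^{-1}(Q)\subseteq X'$ we define
\[\Pi:T^*X''\to P,\quad(u,v)\mapsto(q,p),\qquad p_i:=\frac{Dh(u_i)v_i}{4r_i}.\]
The torus $(S^1)^N$ acts on $T^*X$ with moment map $\mu_j:=\langle\mathrm iu_j,v_j\rangle$. On
\[\cN:=\{\mu=0\}\cap T^*X''\]
we have $v_i=Dh(u_i)^\top p_i$. So $\Pi:\cN\to P$ is the symplectic reduction, and flows and Poisson brackets of invariant functions descend to $P$. The invariant functions
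\[\widetilde K:=(1+\kappa)\sum_i\frac{|v_i|^2}{8r_i}+\kappa\sum_{i<j}\langle p_i,p_j\rangle\ \ge\ K(p),\qquad
\widetilde H:=\widetilde K-U_N(q)\]
agree on $\cN$ with $K$ and $H$. With $R:=r_1\cdots r_N$, the functions $R\widetilde K$ and
\[\Gamma_E:=R\,(\widetilde H-E)\qquad(E\in\bR)\]
extend smoothly to $T^*X'$.

Given $x\in P$, take a lift of $x$ to $\cN$ and its maximal integral curve in $T^*X'$ for the Hamiltonian $\Gamma_{H(x)}$, with parameter $\sigma$. After the change of time $dt=R\,d\sigma$ we call it the \emph{regularized solution} through $x$. It projects to the usual solution until it meets a \emph{binary collision}, that is, a zero of $R$.

Let $D_t\subseteq P$ be the set of points whose regularized solution exists at time $t$ and is not in collision then. We denote its state at that time by $\Psi_t(x)\in P$.

\begin{Lemma}\label{lem:reg}\leavevmode
\begin{enumerate}
\item Along integral curves of $\Gamma_E$ in $\{\Gamma_E=0\}$, the zeros of $R$ are isolated.
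\item For almost all $x\in P$ the regularized solution has no binary collision.
\item $D_t$ is open, and $\Psi_t:D_t\to D_{-t}$ is a symplectomorphism.
\end{enumerate}
\end{Lemma}
\begin{proof}
1. At $u_i=0$ the equation $\Gamma_E=0$ reads $(1+\kappa)|v_i|^2=8Z$, and $du_i/d\sigma$ is a positive multiple of $v_i$.

2. The triples $(u,v,E)$ with $u_i=0$, $\mu=0$ and $\Gamma_E=0$ form a manifold of dimension $3+7(N-1)+1$. The orbits through them sweep out a smooth image of a manifold of dimension $7N-2$, whereas $\dim\cN=7N$.

3. Openness and smoothness follow from the implicit function theorem. By part 2, $\Psi_t$ equals the flow of $H$ on an open dense subset of $D_t$.
\end{proof}

The \emph{ejection set} $\Ej\subseteq P$ consists of the points whose regularized solution has a maximal time interval $(t_-,t_+)$ with
\[t_->-\infty\qquad\text{and}\qquad\int_{t_-}^0K\,dt<\infty .\]
The next lemma will be proved in Sections \ref{sec:asym} and \ref{sec:saddle}.

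\begin{Lemma}\label{lem:thin}
If $Z\notin\cZ_N$, then $\Ej$ is thin.
\end{Lemma}

\section{Approximation by Complete Flows}\label{sec:approx}

In this section we suppose that $T^+\le T<\infty$ on a non-empty open set $O\subseteq P$. Then
\begin{equation}\label{eq:doomed}
\text{no regularized solution starting in $O$ exists on $[0,T]$.}
\end{equation}
Otherwise all nearby regularized solutions would exist beyond time $T$, and by Lemma \ref{lem:reg} almost all of them are usual solutions.

Fix a closed ball $B\subseteq O$, its compact lift $\cB:=\cN\cap\Pi^{-1}(B)$, and a number $E\ge2+\max_B|H|$. On $T^*X'$ we set, for $\eta\ge0$,
\[\Theta:=|u|^2+|v|^2+\sum_{i<j}\frac1{r_{ij}},\qquad
W_\eta:=(1+\eta\Theta)\prod_i(r_i+\eta),\]
and, for $\eta>0$,
\[H_\eta:=\Gamma_E/W_\eta,\qquad K_\eta:=R\widetilde K/W_\eta .\]
These functions are smooth and torus invariant. The function $\Theta$ is proper on $T^*X'$, and
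\[-H_\eta\le\frac{E+NZ/\eta}{1+\eta\Theta}.\]
So $\{H_\eta\le-1/2\}$ is a compact subset of $T^*X'$. Choose $\chi\in C^\infty(\bR)$ that is the identity on $(-\infty,-3/4]$ and vanishes on $[-1/2,\infty)$. Then $\chi\circ H_\eta$ extends by zero to a compactly supported Hamiltonian on $T^*X$. Let $\varphi_\eta$ be its time-$T$ map, and
\[A_\eta:=\varphi_\eta(\cB)\subseteq\{\mu=0\}.\]
We only consider $\eta$ so small that $-C\le H_\eta\le-1$ on $\cB$. Then the orbits starting in $\cB$ are orbits of $H_\eta$.

\begin{Lemma}\label{lem:approx}\leavevmode
\begin{enumerate}
\item $K\le E+U_N$ on $A_\eta\cap T^*X''$.
\item For each $\delta>0$, the set $\bigcup_\eta A_\eta\cap\{\min_ir_i\ge\delta\}$ is relatively compact in $\cN$.
\item If $\eta_n\to0$, then $\Pi(\cN\cap\limsup A_{\eta_n})\subseteq\Ej$.
\end{enumerate}
\end{Lemma}
\begin{proof}
1. This follows from $H_\eta<0$.

2. We use the Lagrange--Jacobi identity. Denote the time of $H_\eta$ by $s$. The function $J:=\frac12\langle u,v\rangle$ equals $\langle q,p\rangle$ on $\cN$. It satisfies $dJ/ds=DH_\eta$, with $D:=\frac12(v\cdot\partial_v-u\cdot\partial_u)$. We have $D\widetilde H=\widetilde K+\widetilde H$, $Dr_i=-r_i$ and $|D\Theta|\le\Theta$. So the factor $w:=R/W_\eta\in[0,1]$ obeys $|D\log w|\le N+1$, and
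\begin{align*}
\frac{dJ}{ds}&=K_\eta+wE+(1+D\log w)H_\eta,\\
\frac{dq_i}{ds}&=w\,\partial_{p_i}K-H_\eta\,\frac{2\eta\,Dh(u_i)v_i}{1+\eta\Theta}.
\end{align*}
The last fraction has norm at most $2$. Along orbits from $\cB$ we obtain
\[dJ/ds\ge K_\eta-C,\qquad|dq/ds|^2\le C(1+K_\eta),\]
with $C$ independent of $\eta$. By continuity this also holds where $R=0$. If such an orbit ends over $(q,p)\in P$ at time $T$, then
\begin{equation}\label{eq:action}
\int_0^TK_\eta\,ds\le C+|q||p|,\qquad\text{hence}\qquad|q|^2\le C(1+|q||p|).
\end{equation}
If $\min r_i\ge\delta$, part 1 bounds $|p|$ and all $1/r_{ij}$. Then \eqref{eq:action} bounds $|q|$.

3. After passing to a subsequence, let $y_n\in A_{\eta_n}$ converge to $y\in\cN$. The numbers $e_n:=-H_{\eta_n}(y_n)$ converge to $e:=E-H(\Pi y)$. Up to the change of time $ds=W_{\eta_n}d\sigma$, the orbit of $y_n$ is the integral curve $\gamma_n$ of
\[\Gamma_E+e_nW_{\eta_n}=W_{\eta_n}(H_{\eta_n}+e_n)\]
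with $\gamma_n(0)=y_n$. These Hamiltonians converge in $C^\infty_{\rm loc}(T^*X')$ to $\Gamma_{E-e}$. Let $\gamma:(\sigma_-,0]\to T^*X'$ be the maximal backward integral curve of $\Gamma_{E-e}$ through $y$. Locally uniformly on $(\sigma_-,0]$ we have $\gamma_n\to\gamma$ and
\[s_n(\sigma):=T-\int_\sigma^0W_{\eta_n}(\gamma_n)\ \longrightarrow\ t(\sigma):=T-\int_\sigma^0R(\gamma).\]

Recall that $\gamma_n(\sigma)\in\cB$ when $s_n(\sigma)=0$. If $t$ took a negative value, $\gamma$ would therefore pass through $\cB$ at $t=0$, contradicting \eqref{eq:doomed}. As $t$ is strictly increasing, it is positive on $(\sigma_-,0]$. By \eqref{eq:action},
\[\int_{t(\sigma)}^TK\,dt=\int_\sigma^0(R\widetilde K)(\gamma)=\lim_{n\to\infty}\int_{s_n(\sigma)}^TK_{\eta_n}\,ds\]
is bounded independently of $\sigma$. Thus $\Pi y\in\Ej$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Baire's theorem and time reversal, it suffices to show that the set $O$ cannot exist.

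Let $(q^0,p^0)$ be the center of $B$. We apply Theorem B with $\ell:=\langle p^0,\pi(\cdot)\rangle$ and $f:=f_0\circ\pi$. Here $f_0\ge0$ is a non-zero bump function near $q^0$, so small in support and $C^1$ norm that $\Lambda\subseteq\cB$. Choose $\eta_n\to0$ and write $\beta_n$ for $\beta_{\varphi_{\eta_n}}$.
\begin{itemize}
\item As $X''$ is dense, there is a $c_0>0$ such that each $\beta_n$ exceeds $2c_0$ at some point $u\in X''$. Starting there, we move all electrons radially outward by a distance $\delta\le1$, along the curve
\[\gamma_i(s):=(1+s\delta/r_i)^{1/2}u_i\qquad(s\in[0,1]),\]
which stays in $X''$. By Lemma \ref{lem:approx}.1, all $(\gamma(s),v)\in A_{\eta_n}$ satisfy
\[|\langle v,\gamma'(s)\rangle|\le\delta\sum_i|p_i|\le C\delta\big(1+(\textstyle\min_ir_i+s\delta)^{-1/2}\big).\]
The integral of the right side is at most $C\sqrt\delta$. So for a small $\delta$ independent of $n$, Theorem B.2 gives points $u^n\in X''$ with $\beta_n(u^n)\ge c_0$, at which all $r_i\ge\delta$.

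\item By Theorem B.1, $A_{\eta_n}$ meets the fiber over $u^n$. By Lemma \ref{lem:approx}.2, a subsequence of $(u^n)$ converges in $\Omega:=\{u\in X''\mid\min r_i>\delta/2\}$, and the sets $A_{\eta_n}\cap T^*\Omega$ are uniformly bounded. Theorem B.3 and Lemma \ref{lem:approx}.3 show that $\cN\cap\Pi^{-1}(\Ej)$ is not thin in $T^*X$.

\item On $\cN$ we have $\{f_1\circ\Pi,f_2\circ\Pi\}=\{f_1,f_2\}\circ\Pi$. So Lemma \ref{lem:thin} implies that $\cN\cap\Pi^{-1}(\Ej)$ is thin. This is a contradiction.\qedhere
\end{itemize}
\end{proof}

\begin{Remark}[Exceptional charges]\label{rem:exc}
For every $Z>0$, the set of non-collision singularities has empty interior. Otherwise, by Baire's theorem, it would contain a set $O$ as above. The construction of the points $u^n$ did not use $Z\notin\cZ_N$. The orbits from $\cB$ that end over $u^n$ have bounded action \eqref{eq:action}, and their initial points accumulate at a lift of some $x\in B$. The limit argument of Lemma \ref{lem:approx}.3, in forward time, gives $\int_0^{T^+(x)}K\,dt<\infty$. So $q(t)$ converges, and $x$ leads to a collision. \hfill$\Diamond$
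\end{Remark}

\section{Asymptotics of Ejection Orbits}\label{sec:asym}

From now on $Z\notin\cZ_N$. We consider the regularized solution through a point of $\Ej$, and shift time so that $t_-=0$. All estimates refer to small $t>0$.

Since $\dot q$ is square integrable, $q(t)$ has a limit as $t\to0$. Let $I$ be the set of electrons that tend to the nucleus, $k:=|I|$ and $\nu:=\kappa/(1+\kappa k)$. We use the cluster coordinates
\[x:=(q_i)_{i\in I},\qquad z_j:=q_j-\nu\sum_{i\in I}q_i\quad(j\notin I).\]
Then $K=\frac12\|\dot x\|^2+\frac12\|\dot z\|^2$ for two Euclidean norms, the first of which is
\begin{equation}\label{eq:norm}
\|x\|^2=\sum_i|x_i|^2-\nu\Big|\sum_ix_i\Big|^2 .
\end{equation}
Gradients and inner products in the variables $x$ and $z$ refer to these norms. The momentum conjugate to $z_j$ is $p_j$, so $\dot z$ is continuous at binary collisions.

The forces between the electrons outside $I$ and the cluster (including the nucleus) are bounded. Hence $E_z:=\frac12\|\dot z\|^2+\sum_{j<l}|z_j-z_l|^{-1}$ satisfies $|\dot E_z|\le C\sqrt{E_z}$, and is bounded. So the $z_j$ have distinct non-zero limits, and $V(x,z):=U_N(q)-U_k(x)$ is smooth near the limit configuration. Between binary collisions,
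\begin{equation}\label{eq:cluster}
\ddot x=\nabla U_k(x)+\nabla_xV,\qquad\ddot z=\nabla_zV,\qquad\tfrac12\|\dot x\|^2-U_k(x)=O(1).
\end{equation}
In particular $(z,\dot z)$ converges.

We have $k\ge2$. Otherwise \eqref{eq:cluster} would keep $(u,v)$ in a compact subset of $T^*X'$. The integral curve would then exist for $\sigma\to-\infty$, with $\int R\,d\sigma<\infty$. Its limit set would be a non-empty invariant subset of $\{R=0\}$, contradicting Lemma \ref{lem:reg}.1.

For attractive potentials the $t^{2/3}$ asymptotics of a collision is classical. For forces of both signs the normalized configuration might approach a secondary collision, see \cite{DQ}. The next lemma rules this out, and it is the only use of $Z\notin\cZ_N$. Let $m(x)$ be the smallest of the distances $|x_i|$ and $|x_i-x_j|$.

\begin{Lemma}\label{lem:force}
$c\,m(x)^{-2}\le\|\nabla U_k(x)\|\le C\,m(x)^{-2}$.
\end{Lemma}
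\begin{proof}
The upper bound is clear. If the lower bound fails, there is by homogeneity a sequence with $m=1$ and $\nabla U_k\to0$. Translate one body of a closest pair to the origin. Along a subsequence, each body converges or goes to infinity. The convergent bodies, at least two in number, form a configuration without collisions in which the force on every electron vanishes. If the nucleus is among them, then $Z\in\cZ_N$. If it is not, an electron at a vertex of their convex hull feels a non-zero force.
\end{proof}

We set $s:=-\log t$, write $'$ for $d/ds$, and define
\[y:=t^{-2/3}x,\qquad F(y):=U_k(y)+\tfrac19\|y\|^2 .\]
The critical points of $F$ are the \emph{central configurations}. We have $y'=\frac23y-t^{1/3}\dot x$ and
\begin{equation}\label{eq:y}
y''=\tfrac13y'+\nabla F(y)+t^{4/3}\nabla_xV .
\end{equation}

\begin{Lemma}\label{lem:asym}
There are no binary collisions for small $t$, and $(y,y')\to(a,0)$ as $s\to\infty$, for a central configuration $a$.
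\end{Lemma}
\begin{proof}
Set $\rho:=\|x\|>0$ and $A(t):=\frac12\int_0^t\|\dot x\|^2$. Then $\rho^2\le2tA$ and $m\le C\rho$.

\emph{Step 1: a virial inequality.} By Lemma \ref{lem:force}, the vector field $Y:=\nabla U_k/\|\nabla U_k\|^{3/2}$ satisfies $\|Y\|\le Cm$, $\|DY\|\le C$ and $\langle Y,\nabla U_k\rangle\ge c/m$. With \eqref{eq:cluster} we get
\[\frac d{dt}\langle Y,\dot x\rangle\ge\frac cm-C\|\dot x\|^2,\qquad|\langle Y,\dot x\rangle|\le C\sqrt m .\]
So $\langle Y,\dot x\rangle$ tends to zero at binary collisions and at $t=0$. Integration gives
\begin{equation}\label{eq:virial}
\int_0^t\frac{d\tilde t}{m(x(\tilde t))}\le C\big(A(t)+\sqrt{\rho(t)}\big).
\end{equation}
It follows that $(t/A)^{1/2}\le C(A+(tA)^{1/4})$, and therefore $A\ge c\,t^{1/3}$.

\emph{Step 2: Sundman's function.} The function $\rho\dot\rho=\langle x,\dot x\rangle$ is continuous at binary collisions, and its derivative is $\frac12\|\dot x\|^2+O(1)$. Since $\rho^2=o(t)$, we get $\rho\dot\rho=A+O(t)$. By Step 1, $\dot\rho>0$ and $\rho\ge c\,t^{2/3}$. With $\omega:=x/\rho$, the positive function $S:=\sqrt\rho\,\dot\rho$ satisfies
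\[\dot S=\tfrac12\rho^{3/2}\|\dot\omega\|^2+O(t^{-1/3}).\]
Hence $\int_0\rho^{3/2}\|\dot\omega\|^2dt<\infty$, and $S$ has a finite limit at $t=0$. As $S=\frac23\frac d{dt}\rho^{3/2}$, the norm $\|y\|=t^{-2/3}\rho$ has a finite positive limit. Consequently $A=O(t^{1/3})$ and $\int^\infty\|\omega'\|^2ds<\infty$. So the oscillation of $y$ on $[s,s+1]$ tends to zero.

Now \eqref{eq:virial} bounds $\int_s^{s+1}m(y)^{-1}$ uniformly in $s$. Since $m$ is Lipschitz, $m(y)\ge c$ for large $s$. Thus $y$ stays in a compact set on which $F$ is analytic. By \eqref{eq:cluster} and \eqref{eq:y}, $y'$ and $y''$ are bounded. Together with the vanishing oscillation this gives $y'\to0$.

\emph{Step 3: convergence.} We follow Haraux and Jendoubi \cite{HJ}. For gravitational collisions, such an argument is given by Wang and Yu \cite{WY}. Set $n:=\|y'\|+\|\nabla F(y)\|+e^{-s}$ and
\[L:=\tfrac12\|y'\|^2-F(y)+\varepsilon\langle\nabla F(y),y'\rangle-C_1e^{-2s}.\]
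For small $\varepsilon>0$ and large $C_1$, \eqref{eq:y} yields $L'\ge c\,n^2$. Let $a$ be an accumulation point of $y$. Then $\Delta:=-F(a)-L$ decreases to zero, and $0<\Delta\le|F(y)-F(a)|+Cn^2$.

By the gradient inequality of \L ojasiewicz, $|F-F(a)|^\vartheta\le C\|\nabla F\|$ on a ball around $a$, for some $\vartheta\in[\frac12,1)$. While $y$ is in this ball, $\Delta^\vartheta\le Cn$, and so
\[-(\Delta^{1-\vartheta})'\ge c\,n\ge c\,\|y'\| .\]
Start at a time when $\Delta$ and $\|y-a\|$ are small. Then $y$ cannot leave the ball, and it has finite length. Thus $y\to a$. Finally $\int^\infty n^2ds<\infty$ gives $\nabla F(a)=0$.
\end{proof}

\section{Instability of Central Configurations}\label{sec:saddle}

For $k=2$ the following fact is the angular mode in Wannier's analysis of double ionization \cite{Wa}. We need it for all $k$, without knowing the central configurations.

\begin{Lemma}\label{lem:saddle}
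Let $k\ge2$. At every central configuration $a$, the Hessian $D^2F(a)$ has a negative eigenvalue.
\end{Lemma}
\begin{proof}
Write $a_i=r_in_i$ with $|n_i|=1$, and $r_{ij}=|a_i-a_j|$. Consider the symmetric form
\[b(\xi,\xi):=\sum_i\frac{Z|\xi_i|^2}{r_i^3}-\sum_{i<j}\frac{|\xi_i-\xi_j|^2}{r_{ij}^3}-\frac29\|\xi\|^2=:\sum_{i,j}b_{ij}\,\xi_i\cdot\xi_j .\]
By \eqref{eq:norm}, $b_{ij}=r_{ij}^{-3}+2\nu/9>0$ for $i\ne j$. Since $dF(a)=-b(a,\cdot)$, we have $b(a,\cdot)=0$. If $\xi_i\cdot n_i=0$ for all $i$, then
\begin{equation}\label{eq:hess}
D^2F(a)(\xi,\xi)=-b(\xi,\xi)-3\sum_{i<j}\frac{((a_i-a_j)\cdot(\xi_i-\xi_j))^2}{r_{ij}^5}\le-b(\xi,\xi).
\end{equation}
We use the three variations $\xi^e_i:=r_i(e-(e\cdot n_i)n_i)$, where $e$ runs through an orthonormal basis of $\bR^3$. Set $c_{ij}:=n_i\cdot n_j$. Subtracting $2b(a,a)=0$, we find
\[\sum_eb(\xi^e,\xi^e)=\sum_{i,j}b_{ij}r_ir_j(1+c_{ij}^2)=\sum_{i\ne j}b_{ij}r_ir_j(1-c_{ij})^2 .\]
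By \eqref{eq:hess} this proves the lemma, unless all $n_i$ are equal. In that case $b(a,\cdot)=0$ would give
\[\frac Z{r_i^2}-\frac29\Big(r_i-\nu\sum_jr_j\Big)=\sum_{j\ne i}\frac{\operatorname{sign}(r_i-r_j)}{r_{ij}^2}.\]
The right side is negative for the innermost electron and positive for the outermost one. The left side is larger for the innermost one. So this case does not occur.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
Fix the cluster $I$. With $\tau:=t^{1/3}$ and $\zeta:=\dot z$, equations \eqref{eq:cluster} and \eqref{eq:y} become the autonomous system
\begin{equation}\label{eq:auto}
\begin{gathered}
y''=\tfrac13y'+\nabla F(y)+\tau^4\nabla_xV(\tau^2y,z),\qquad\tau'=-\tau/3,\\
z'=-\tau^3\zeta,\qquad\zeta'=-\tau^3\nabla_zV(\tau^2y,z)
\end{gathered}
\end{equation}
for $(y,y',\tau,z,\zeta)$. By Lemma \ref{lem:asym}, each ejection orbit converges to a rest point $o=(a,0,0,z_0,\zeta_0)$, near which the system is smooth.

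\emph{Linearization.} At $o$ the variables $(y,y')$ decouple from the others. An eigenvalue $\alpha$ of $D^2F(a)$ contributes the two roots of $\lambda^2-\lambda/3-\alpha$. By homogeneity, $a$ is an eigenvector with $\alpha=2/3$ and roots $1$, $-2/3$. Lemma \ref{lem:saddle} gives a unit eigenvector $\xi\perp a$ with $\alpha<0$. For it, \emph{both} roots have positive real part. So the three covectors
\[l_0:=\langle a,dy'+\tfrac23dy\rangle,\qquad l_1:=\langle\xi,dy\rangle,\qquad l_2:=\langle\xi,dy'\rangle\]
vanish on the center-stable subspace.

By the center-stable manifold theorem \cite[Theorem III.7]{Sh}, there are an open neighborhood $\mathcal U$ of $o$ and a $C^1$ graph, tangent at $o$ to this subspace, that contains every forward orbit staying in $\mathcal U$. Hence there are $G_0,G_1,G_2\in C^1(\mathcal U)$ that vanish on all these orbits, with $dG_i(o)=l_i$.

\emph{Return to phase space.} For $\tau>0$ we write $G_i$ as a function $g_i$ of $t$ and of the phase space point $(x,\dot x,z,\dot z)$. At a fixed phase space point,
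\[t\partial_ty=-\tfrac23y,\qquad t\partial_ty'=-\tfrac23y+\tfrac13y',\qquad t\partial_t\tau=\tfrac13\tau .\]
At fixed $t$, the non-zero brackets of orthonormal components are $\{y_i,y_i'\}=-1/\tau$ and $\{z_i,\zeta_i\}=1$. Therefore, as we approach $o$, all $\tau\{g_i,g_j\}$ remain bounded, and
\[t\partial_tg_0\to-\tfrac{10}9\|a\|^2,\qquad t\partial_tg_1\to0,\qquad t\partial_tg_2\to0,\qquad\tau\{g_1,g_2\}\to-1 .\]
After shrinking $\mathcal U$, we can locally solve $g_0=0$ for $t$ and insert the result into $g_1$ and $g_2$. This gives $C^1$ functions $f_1,f_2$ on an open subset of $P$, with
\[df_i=dg_i-\frac{\partial_tg_i}{\partial_tg_0}\,dg_0\qquad(i=1,2),\]
the differentials on the right being taken at fixed $t$. Thus $\tau\{f_1,f_2\}\le-1/2$ if $\mathcal U$ is small. Countably many such local solutions cover $\{g_0=0\}$. So the phase space points that correspond to $\{G_0=G_1=G_2=0,\ \tau>0\}$ form a thin set.

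\emph{Conclusion.} For each of the finitely many clusters, countably many neighborhoods $\mathcal U$ cover the rest points $o$. So there is one thin set $\Sigma\subseteq P$ that contains every ejection orbit for all sufficiently small times. Then $\Ej\subseteq\bigcup_{t\in\mathbb Q}\Psi_t(\Sigma\cap D_t)$, which is thin by Lemma \ref{lem:reg}.3.
\end{proof}

\section{Limits of Hamiltonian Images}\label{sec:sheaves}

We prove Theorem B in Tamarkin's framework \cite{Ta,GS}. The passage from fibers to the whole space in part 1 is akin to the one of Guillermou and Vichery \cite{GVi}. The limit in part 3 is the one used by Guillermou in his proof of the Gromov--Eliashberg theorem \cite{Gu}.

A \emph{sheaf} means an object of the derived category of sheaves of vector spaces over a fixed field $\mathbf k$. Its microsupport \cite{KS} is denoted by $\MS$. On $T^*(M\times\bR)$ we use coordinates $(u,t;\xi,\tau)$, and $T_c$ is the direct image under $t\mapsto t+c$. A sheaf $\cF$ on $X\times\bR$ is \emph{carried by} $A\subseteq T^*X$ if all non-zero covectors in $\MS(\cF)$ satisfy $\tau>0$ and $(u,\xi/\tau)\in A$. We use four known facts.

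\begin{description}
\item[(S1)] For sheaves with $\MS(\cF)\subseteq\{\tau\ge0\}$ and $c\ge0$ there are natural morphisms $\theta_c(\cF):\cF\to T_c\cF$, with $\theta_{c+c'}=T_c(\theta_{c'})\circ\theta_c$. They are compatible with inverse images under maps that commute with the translations in $t$. They are isomorphisms if $\cF$ is locally constant. On $\bR$, $\theta_c(\mathbf k_{[a,b)})\ne0$ exactly for $c<b-a$. See \cite{GS,GV}.

\item[(S2)] Let $\cF$ be bounded, compactly supported and carried by a compact set $A$, and let $\varphi$ be as in Theorem B. Then there is a bounded, compactly supported sheaf $\cF^\varphi$ carried by $\varphi(A)$, such that $\theta_c(\cF^\varphi)=0$ if and only if $\theta_c(\cF)=0$. This is the quantization of Hamiltonian isotopies \cite{GKS,GS}.

\item[(S3)] Let $\cF$ be as in (S2), and let $\Phi_s:M\times\bR\to X\times\bR$, $s\in[0,1]$, be a smooth family of maps commuting with the translations. Suppose that $|\langle(\xi,\tau),\partial_s\Phi_s\rangle|\le g(s)\tau$ for all covectors of $\MS(\cF)$ along $\Phi_s$, with $g\ge0$ continuous. Then for every $a>\int_0^1g$, the morphism $\theta_{2a}(\Phi_0^{-1}\cF)$ factors through $T_a\Phi_1^{-1}\cF$. This is the homotopy estimate of Asano and Ike \cite[Section 4]{AI}, applied to the non-characteristic inverse image $\Phi^{-1}\cF$.

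\item[(S4)] The microsupports of $\bigoplus\cF_n$ and $\prod\cF_n$ lie in the closure of $\bigcup\MS(\cF_n)$, see \cite[Section 3]{GV}. If two $C^1$ functions vanish on a relatively open part of a microsupport, then so does their Poisson bracket. This follows from the involutivity theorem \cite[Theorem 6.5.4]{KS}. We use it for unbounded complexes, for which see \cite{RS} and \cite[Part 1]{Gu}.
\end{description}

By naturality, in the situation of (S3),
\begin{equation}\label{eq:factor}
\theta_{2a+c}(\Phi_0^{-1}\cF)\ \text{ factors through the morphism }\ \theta_c(T_a\Phi_1^{-1}\cF).
\end{equation}

\begin{Lemma}\label{lem:local}
Let $\cF$ be as in {\rm(S2)}, and let $O\subseteq X\times\bR$ be an open ball with center $o$ and radius $\rho$. Suppose that $|\xi|\le L\tau$ on $\MS(\cF)$ over $O+(\{0\}\times\bR)$, and let $a>(L+1)\rho$.
\begin{enumerate}
\item If $\theta_c(\cF)$ vanishes on all stalks, then $\theta_{2a+c}(\cF)|_O=0$.
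\item If $\theta_{2a}(\cF)$ does not vanish on the stalk at $o$, then some class in some $H^j(O;T_a\cF)$ has a non-zero germ at every point of $O$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We apply (S3) with $M=O$ and $\Phi_s(m,t):=(1-s)m+so+(0,t)$, and restrict to $O\times\{0\}$. There $\Phi_0^{-1}\cF$ becomes $\cF|_O$, and $\Phi_1^{-1}\cF$ becomes the constant sheaf with stalk $\cF_o$. The same holds for translates of $\cF$. So part 1 follows from \eqref{eq:factor}.

For part 2 we reverse the homotopy. The constant morphism on $O$ given by $\cF_o\to(T_{2a}\cF)_o$ then factors through $(T_a\cF)|_O$. As $\mathbf k$ is a field, some element of some $H^j(\cF_o)$ has a non-zero image in $H^j((T_{2a}\cF)_o)$. Its image in $H^j(O;T_a\cF)$ is the required class.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $Y:=\{(u,t)\mid0\le t+\ell(u)<f(u)\}$. The exact sequence
\[0\to\mathbf k_Y\to\mathbf k_{\{t+\ell\ge0\}}\to\mathbf k_{\{t+\ell-f\ge0\}}\to0\]
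shows that $\mathbf k_Y$ is carried by $\Lambda$. The morphism $\theta_c(\mathbf k_Y)$ is non-zero for $c<\max f$ by (S1). It is zero for $c>\max f$, since then the supports are disjoint. By (S2) the same holds for $\cF:=(\mathbf k_Y)^\varphi$, which is carried by $\varphi(\Lambda)$. We define
\[\beta_\varphi(u):=\inf\{c\ge0\mid\theta_c(\cF)\text{ vanishes on all stalks over }\{u\}\times\bR\}.\]

\emph{Part 2} follows from \eqref{eq:factor}, applied to $\Phi_s(t):=(\gamma(s),t)$ and to the reversed curve. Since $\varphi(\Lambda)$ is compact, it also shows that $\beta_\varphi$ is continuous.

\emph{Part 1.} If $\varphi(\Lambda)$ misses $T_u^*X$, then $\cF$ is locally constant near $\{u\}\times\bR$. Having compact support, it vanishes there, and $\beta_\varphi(u)=0$.

Now let $c>\sup\beta_\varphi$. By Lemma \ref{lem:local}.1 there is a $\rho>0$ such that $\theta_c(\cF)$ and all its translates vanish on every ball of radius $\rho$. We cover $\bR^{d+1}$ by $d+2$ open sets, each a disjoint union of open sets of diameter less than $\rho$. On each of these $d+2$ sets all translates of $\theta_c(\cF)$ vanish.

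If $\psi:\cF\to\cF'$ vanishes on an open set $V$ and $\psi':\cF'\to\cF''$ vanishes on an open set $V'$, then $\psi'\psi$ vanishes on $V\cup V'$. Indeed, on the union $\psi$ factors through $\cF_{V'\setminus V}$. This sheaf is an extension by zero from $V'$, so morphisms out of it are determined by their restrictions to $V'$. By induction $\theta_{(d+2)c}(\cF)=0$. Hence $(d+2)c\ge\max f$.

\emph{Part 3.} Let $\cF_n$ be the sheaf belonging to $\varphi_n$, and let $L$ bound $|v|$ over $\Omega$. Choose $a>0$ with $2a<\inf\beta_{\varphi_n}(u_n)$, and then a small $\rho<a/(L+1)$. For large $n$, Lemma \ref{lem:local}.2 applies at some point $(u_n,t_n)$. We discard finitely many $n$, translate each $\cF_n$ in $t$, and shift its degree. Then there are classes $\alpha_n\in H^0(O;\cF_n)$ with nowhere vanishing germs, on the fixed ball $O$ of radius $\rho/2$ around $o:=(u_\infty,0)$. Let
\[\cG:=\operatorname{Cone}\Big(\bigoplus_n\cF_n\to\prod_n\cF_n\Big).\]
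The germ at $o$ of the class $(\alpha_n)_n\in H^0(O;\prod\cF_n)$ has infinitely many non-zero projections. So it does not come from $(\bigoplus\cF_n)_o=\bigoplus(\cF_n)_o$, and $\cG_o\ne0$.

For $c>\max f$, the morphism $\theta_c$ vanishes on the sum and on the product, and so $\theta_{2c}(\cG)=0$. By (S1), $\cG$ is not locally constant on $\Omega\times\bR$. Thus the locally compact set $S$ of non-zero covectors of $\MS(\cG)$ over $\Omega\times\bR$ is non-empty.

The cone $\cG$ does not change if we omit finitely many $\cF_n$. By (S4) and the bound $|\xi|\le L\tau$, all points of $S$ therefore satisfy
\[\tau>0,\qquad\varpi(u,t;\xi,\tau):=(u,\xi/\tau)\in A_\infty:=T^*\Omega\cap\limsup\varphi_n(\Lambda).\]
Suppose that $A_\infty$ is thin. Then it is covered by countably many compact sets, each contained in some $\{f_1=f_2=0\}$ with $\{f_1,f_2\}\ne0$. By Baire's theorem, for one of these pairs $f_1\circ\varpi$ and $f_2\circ\varpi$ vanish on a non-empty open part of $S$. Their Poisson bracket is $\tau^{-1}\{f_1,f_2\}\circ\varpi\ne0$. This contradicts (S4).
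\end{proof}

\section{Open Questions}\label{sec:open}

For $Z\in\cZ_N$, a cluster might leave a collision while staying close to a static equilibrium, and Lemma \ref{lem:asym} is not available. Theorem A would extend to these charges if such orbits were shown to form a thin set. For physical atoms it would suffice to show that no $\cZ_N$ contains an integer.

For molecules with several fixed nuclei, the Lagrange--Jacobi identity no longer gives the bound \eqref{eq:action}. For gravitation, the analog of Lemma \ref{lem:saddle} is false, since the corresponding function $F$ attains its minimum. Both cases need further ideas.

Finally, our argument finds an open set of solutions that exist up to time $T$ inside every ball, but it gives no lower bound on the volume of that set. Whether almost every motion of an atom with many electrons is global remains open.

\end{document}
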